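\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb R)}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\te}{\theta}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\begin{document}

\title[The Denjoy problem for quasiperiodic cocycles]
{Smooth Denjoy Counterexamples and Analytic Minimality for Quasiperiodic
$\SL$ Cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Denjoy's minimality theorem fails for quasiperiodically forced
circle diffeomorphisms, even for projective actions of $C^\infty$
Schr\"odinger cocycles. For every Diophantine frequency and every rationally
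independent rotation number, we construct such a cocycle whose projective
action is transitive but not minimal. There are also $C^\infty$ examples in
every nontrivial homotopy class. All of them have positive Lyapunov exponent.
We then prove that no analytic example with positive exponent exists: the
minimal set of an analytic nonuniformly hyperbolic cocycle with Diophantine
frequency is the whole torus or a filled-in strip. Both proofs follow the
stable and unstable directions through a sequence of time scales.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

Let $\T=\R/\Z$, and let $\SL$ act on the circle $\PP=\R\cup\{\infty\}$ by
M\"obius maps. An irrational number $\al$ and a continuous map $A:\T\to\SL$
define a cocycle. Its \emph{projective action} is the torus map
\[
f_A:\T\times\PP\to\T\times\PP,\qquad f_A(\te,x)=(\te+\al,A(\te)x).
\]
For $n\ge0$ we write $A_n(\te)=A(\te+(n-1)\al)\cdots A(\te)$ and
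$A_{-n}(\te)=A_n(\te-n\al)^{-1}$. The Lyapunov exponent is
\[
L(A)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n\|\,d\te
=\inf_{n\ge1}\frac1n\int_\T\log\|A_n\|\,d\te .
\]
The cocycle is \emph{uniformly hyperbolic} if $\|A_n(\te)\|\ge ce^{cn}$ for
some $c>0$, all $\te$ and all $n\ge0$. This is equivalent to the existence of
a continuous hyperbolic splitting \cite{Yo}. It is \emph{nonuniformly
hyperbolic} if $L(A)>0$ and it is not uniformly hyperbolic.

The homotopy class of $A$ is determined by the degree $d\in2\Z$ of the loop
$\te\mapsto A(\te)x$ in $\PP$. If $d=0$, all orbits of $f_A$ turn around $\PP$
at the same mean speed, the \emph{fibered rotation number} $\rho(A)\in\R/\Z$
\cite{H}. The main example is the Schr\"odinger cocycle
\[
S^{E-v}(\te)=\begin{pmatrix}E-v(\te)&-1\\1&0\end{pmatrix}.
\]
It transports the ratios $\psi_n/\psi_{n-1}$ of the solutions of
\begin{equation}\label{eq:sch}
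\psi_{n+1}+\psi_{n-1}+v(\te+n\al)\psi_n=E\psi_n ,
\end{equation}
and its rotation number is the integrated density of states at $E$, modulo $1$.

Denjoy's theorem says that a $C^2$ circle diffeomorphism with irrational
rotation number is minimal. We study the corresponding question under
quasiperiodic forcing. If $1,\al,\rho$ are rationally independent and the map
is smooth, must every orbit be dense in the torus?

\subsection{Statement of Main Results}
Throughout, $\al$ is \emph{Diophantine}: for some $\kappa>0$ and some integer
$\tau\ge2$,
\[
\|n\al\|_\T\ge\kappa|n|^{-\tau}\quad\text{for all }n\neq0 .
\]
The answer to the question is negative.

\begin{theorem}\label{t.main}
Let $\rho\in(0,1)$ be such that $1,\al,\rho$ are rationally independent. There
is $v\in C^\infty(\T,\R)$ such that the Schr\"odinger cocycle $A=S^{-v}$ has
the following properties.
\begin{enumerate}
\item $\rho(A)=\rho$ and $L(A)>0$.
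\item $f_A$ is topologically transitive but not minimal.
\item There is $C$ such that for every $\te$, equation \eqref{eq:sch} with
$E=0$ has a real solution with $C^{-1}\le|\psi_{n+1}/\psi_n|\le C$ for all
$n\in\Z$.
\end{enumerate}
\end{theorem}

In particular, a Diophantine condition on the pair $(\al,\rho)$ does not
restore minimality. A topological twist does not restore it either.

\begin{theorem}\label{t.degree}
Every nontrivial homotopy class of maps $\T\to\SL$ contains a $C^\infty$ map
$A$ such that $L(A)>0$ and $f_A$ is topologically transitive but not minimal.
\end{theorem}

In both theorems $C^\infty$ cannot be replaced by $C^\omega$. For
$M\subset\T\times\PP$, let $M_\te$ denote the fiber of $M$ over $\te$.

\begin{theorem}\label{t.analytic}
Let $A\in C^\omega(\T,\SL)$ be nonuniformly hyperbolic. Then every fiber of the
unique minimal set $M$ of $f_A$ is connected. Moreover, either $f_A$ is
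minimal, or all of the following hold:
\begin{enumerate}
\item $A$ is homotopic to a constant and $\rho(A)\in\al\Z$ modulo $1$;
\item every $M_\te$ is a point or a proper closed arc;
\item for almost every $\te$, the endpoints of $M_\te$ are the stable and the
unstable direction.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c.amo}
Let $v(\te)=2\lambda\cos2\pi\te$ with $\lambda>1$, and let $\Sigma$ be the
spectrum of the almost Mathieu operator \eqref{eq:sch}. The projective action
of $S^{E-v}$ is minimal if and only if $E\in\Sigma$ and $E$ is not an endpoint
of a component of $\R\setminus\Sigma$.
\end{corollary}

\subsection{Remarks on Denjoy theory}
J\"ager and Stark \cite{JS} gave a Poincar\'e-type classification of
quasiperiodically forced circle homeomorphisms. J\"ager and Keller \cite{JK}
adapted Denjoy's distortion argument to forced diffeomorphisms. For rationally
independent $1,\al,\rho$ it yields transitivity, and it leaves minimality
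undecided.

B\'eguin, Crovisier, J\"ager and Le Roux \cite{BCJL} constructed transitive
non-minimal forced \emph{homeomorphisms}. This is the closest earlier result
to Theorem~\ref{t.main}. They also restricted the possible minimal sets of
projective actions; see \cite{BjJ,HY} for related classifications. These works
leave open whether transitive non-minimal behavior can occur for smooth maps,
and whether it can occur for cocycles. To our knowledge neither question had
been answered. Theorem~\ref{t.main} answers both with one example.

For cocycles not homotopic to a constant, transitivity goes back to
\cite{KKHO}. Avila and Krikorian \cite{AK} proved minimality for sufficiently
smooth monotonic cocycles. Theorem~\ref{t.degree} shows that minimality does
not extend to the whole homotopy class.

Our construction starts from the analysis of Wang and Zhang \cite{WZ}, which
builds on Young \cite{Y}. They follow the angle between the finite-time stable
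and unstable directions on small critical intervals. Their key step concerns a
\emph{resonance}, where the orbit of one critical interval runs into another.
The angle is then composed with a M\"obius map of very large distortion, and
the two directions may separate. In \cite{WZ} resonances are an obstacle. Here
we create one at every scale.

We begin with a discontinuous cocycle whose stable and unstable directions stay
in a bounded part of $\R\subset\PP$. Each resonance moves the discontinuities
further along their orbits and makes them exponentially smaller, while the two
directions stay bounded. In the limit the discontinuities disappear. Building
nonuniform hyperbolicity by successive pinching goes back to Millionshchikov
\cite{Mi}. The use of flat tangencies to keep such perturbations small in
$C^\infty$ is due to Wang and You \cite{WY}.

\subsection{Remarks on minimal sets of nonuniformly hyperbolic cocycles}
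Uniqueness of the minimal set is classical; see \cite{H,BjJ}. Herman \cite{H}
studied examples in which it lies between two semicontinuous invariant graphs,
and asked whether it fills the region that it bounds.

Bjerkl\"ov proved this filled-in property at the bottom of the spectrum
\cite{B2}. He also proved minimality for a large set of energies \cite{B1}, and
described the dynamics at all energies for cosine-like potentials \cite{B3}.
See \cite{FGJ} for nonlinear maps. These results allow finite smoothness, but
they need a large parameter and a nondegeneracy condition.
Theorem~\ref{t.analytic} gives the filled-in property, and minimality, for
analytic cocycles with Diophantine frequency without either assumption.

\subsection{Generalization and Further Developments}
The induction does not use the Schr\"odinger form. It turns any configuration
in the sense of Definition~\ref{d.conf} into a smooth cocycle with a bounded
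orbit over every phase. We do not treat Liouville frequencies. We also do not
decide whether an analytic cocycle with zero exponent, or an analytic nonlinear
forced map, can be transitive without being minimal.

\subsection{Structure of the Paper}
Section~\ref{s.prelim} contains the definitions and four elementary lemmas,
which are proved in Appendix~\ref{s.app}. Section~\ref{s.start} gives the
initial cocycle, and Section~\ref{s.ind} the induction step.
Theorems~\ref{t.main} and~\ref{t.degree} are proved in Section~\ref{s.limit}.
Section~\ref{s.analytic} proves Theorem~\ref{t.analytic} and can be read
independently. Corollary~\ref{c.amo} is derived in Appendix~\ref{s.amo}.

\section{{\bf Preliminaries}}\label{s.prelim}

Identify the universal cover of $\PP$ with a line on which the lifts of
$\infty$ are the integers and the deck transformation is $y\mapsto y+1$. We
call $(j,j+1)$ the $j$th \emph{sheet}. It is an increasing copy of
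$\R\subset\PP$. Let $\G$ be the universal covering group of $\SL$, which acts
on this line. We use the same letter for an element of $\G$, its matrix and its
M\"obius map. Unipotent matrices are lifted to $\G$ along their one-parameter
subgroups. Let $T_t$ be the translation $x\mapsto x+t$ of $\PP$.

A \emph{piecewise smooth} function is right-continuous, has finitely many
singular points per period, and is $C^\infty$ up to the boundary between them.
By $\|\cdot\|_r$ we mean the maximum of its $C^r$ norms on the pieces. We write
$B(a,r)=[a-r,a+r]$.

Fix $d\in2\Z$ and a right-continuous step function $k:\R\to\Z$ with
$k(\te+1)=k(\te)+d$. Put $k_n(\te)=\sum_{j=0}^{n-1}k(\te+j\al)$.

\begin{defi}
A \emph{strip system} consists of piecewise smooth maps $F:\R\to\G$ and
$u,s:\T\to\R$ with the following properties: $F(\te+1)=F(\te)+d$; $u<s$; and
$F(\te)$ maps the copy of $[u(\te),s(\te)]$ in sheet $0$ onto the copy of
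$[u(\te+\al),s(\te+\al)]$ in sheet $k(\te)$.
\end{defi}

For a strip system put
\[
g=s-u,\qquad
\varphi=\frac12\log\frac{\partial_xF(s)}{\partial_xF(u)},\qquad
\Phi_n(\te)=\sum_{j=0}^{n-1}\varphi(\te+j\al),\qquad \e_n=e^{-\Phi_n}.
\]
In our systems $\Phi_n$ grows linearly. Thus $u$ and $s$ are the unstable and
stable directions, and $g$ measures the angle between them. On the fiber over
$\te$ we use the coordinate
\[
\xi=\frac{s(\te)-x}{g(\te)},
\]
in which $s$ is $0$ and $u$ is $1$. Let $Y_\te(b)$ be the map of this fiber
given by $1/\xi\mapsto1/\xi+b$. Its matrix is
\begin{equation}\label{eq:Y}
Y_\te(b)=I+\frac b{g}\begin{pmatrix}-s&s^2\\-1&s\end{pmatrix}.
\end{equation}
The next lemma is our form of the resonance formula of \cite{WZ}.

\begin{lemma}\label{l.transport}
For $n\ge0$ and $b\in\R$ we have
$F_n(\te)Y_\te(b)=Y_{\te+n\al}(b\e_n)F_n(\te)$, where $\e_n=\e_n(\te)$. In the
coordinates $\xi$, this map $G$ is
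\begin{equation}\label{eq:h}
h(\xi)=\frac{\xi}{w(\xi)},\qquad w(\xi)=\e_n+(1-\e_n+b\e_n)\xi .
\end{equation}
If $w>0$ on $[y_1,y_2]$ and $x_i$ is the point with coordinate $y_i$, then
\begin{equation}\label{eq:diff}
h(y_2)-h(y_1)=\frac{\e_n(y_2-y_1)}{w(y_1)w(y_2)},\qquad
\frac12\log\frac{\partial_xG(x_1)}{\partial_xG(x_2)}
=\log\frac{w(y_2)}{w(y_1)} .
\end{equation}
\end{lemma}

We now describe the discontinuities that $F$ is allowed to have.

\begin{defi}\label{d.gate}
A \emph{forward gate} of size $(Q,R)$ consists of a center $a\in\T$, an integer
$\ell\ge1$, and piecewise smooth functions $p,\beta,\gamma$ on $P=B(a,1/Q)$
such that:
\begin{itemize}
\item[(G1)] $2\le p\le Q$, $0\le\beta\le1$ and $g/Q\le\gamma\le g$. The
functions $s$ and $\gamma$ are smooth near $a$.
\item[(G2)] For all $\te\in P$ and $n\ge0$, $F_n(\te)$ maps
$[s(\te)-4Qg(\te),s(\te)]$ into $[-R,R]$.
\end{itemize}
The two \emph{corrections} of the gate are the substitutions, for $\te\in P$,
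\begin{align*}
F(\te-\al)&\ \longrightarrow\ T_{-p(\te)g(\te)}\,F(\te-\al),\\
F(\te+(\ell-1)\al)&\ \longrightarrow\
Y_{\te+\ell\al}\big(\beta(\te)\e_\ell(\te)\big)\,F(\te+(\ell-1)\al).
\end{align*}
We say that they are \emph{attached} to $a-\al$ and to $a+(\ell-1)\al$
respectively. The \emph{defect} of the gate is
\[
\sup_{\te\in P}\ \max\{g(\te),\ \e_\ell(\te)/g(\te+\ell\al)\}.
\]
\end{defi}

Let $\iota(x)=-x$. The \emph{reversed} system has frequency $-\al$, maps
$\iota F(\te-\al)^{-1}\iota$ and strip $[-s,-u]$. It has the same $g$, and
$\varphi(\te)$ is replaced by $\varphi(\te-\al)$. A \emph{backward gate} is a
forward gate of the reversed system. Its corrections multiply $F$ on the right.
The first one replaces $F(\te)$ by $F(\te)T_{-p(\te)g(\te)}$ and is attached to
the center.

\begin{lemma}\label{l.w}
Let $\te$ belong to the interval $P$ of a forward gate. Let $n\ge0$,
$0\le b\le1$ and $0\le\xi\le2Q$. Then $\e_n\le2$, and the function $w$ in
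\eqref{eq:h} satisfies
\[
\frac{\e_n+\xi}{10Q}\le w(\xi)\le\e_n+\xi .
\]
Moreover, $F_n(\te)Y_\te(b)$ sends the point with coordinate $\xi$ into
$[-R,R]$.
\end{lemma}

Let $c_1,\dots,c_m\in\T$ be the jump points of $k$. We assume, after decreasing
$\kappa$, that
\begin{equation}\label{eq:dc}
\|c_i-c_j+n\al\|_\T\ge\kappa(1+|n|)^{-\tau}\qquad(i\ne j,\ n\in\Z).
\end{equation}
By the Borel--Cantelli lemma, almost every value of a difference $c_i-c_j$
satisfies this for some $\kappa>0$.

\begin{defi}\label{d.conf}
A \emph{configuration} of size $(Q,R,\lambda)$, with $R\ge1$, is a strip system
together with $2m$ gates of size $(Q,R)$ such that:
\begin{itemize}
\item[(C1)] $[u,s]\subset[-R,R]$, $|\log g|\le Q$, $|\varphi|\le Q$, and
$\Phi_n\ge\lambda n-Q$ for all $n\ge0$.
\item[(C2)] For each $i$ there is one forward gate with center $c_i+n\al$ for
some $n\ge1$, and one backward gate with center $c_i-n\al$ for some $n\ge0$. In
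both cases $n+\ell\le Q$. The maps $F,u,s$ and all the functions
$p,\beta,\gamma$ are smooth outside
\[
Z=\{c_i+j\al:\ 1\le i\le m,\ |j|\le Q\}.
\]
\item[(C3)] Near every point, $F$ becomes a smooth $\G$-valued map once the
corrections attached to that point, if there are any, have been made.
\end{itemize}
We denote by $\delta$ the largest defect of the gates. We denote by $M_r$ the
largest of $Q$, $R$ and the norms $\|\cdot\|_r$ of
$u,s,\log g,\varphi,p,\beta,\log\gamma$.
\end{defi}

By (C3), $F$ has at most $4m$ singular points per period. The last two lemmas
will be applied to the limit of the induction.

\begin{lemma}\label{l.trans}
Let $A:\R\to\G$ be continuous, with $A(\te+1)=A(\te)+d$. Suppose that for every
$\te$ some point of sheet $0$ is sent by $A_n(\te)$ to sheet $k_n(\te)$ for all
$n\ge0$. If $d=0$, then $\rho(A)=\int_0^1k$ modulo $1$. If $d\neq0$, or if
$d=0$ and $\int_0^1k\notin\Z+\al\Z$, then $f_A$ is topologically transitive.
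\end{lemma}

\begin{lemma}\label{l.form}
Suppose that the lower left entry of $A\in C^\infty(\T,\SL)$ never vanishes.
Then $f_A$ is conjugate to the projective action of $S^{-v}$, for some
$v\in C^\infty(\T,\R)$, by a smooth change of variables that is affine and
increasing on each fiber.
\end{lemma}

\section{{\bf Getting started}}\label{s.start}

\subsection{The initial data}
Assume that all jumps of $k$ equal $\pm1$. We need a function
$\varphi:\T\to[-2,10]$, smooth outside the points $c_i$ and right-continuous,
such that:
\begin{itemize}
\item[(I1)] near each $c_i$, $\varphi=-\log3$ on the side where $k$ is larger,
and $\varphi=\log3$ on the other side;
\item[(I2)] $\varphi=10$ outside an open set $V$ that contains all the $c_i$
and satisfies $V\cap(V+\al)=\varnothing$.
\end{itemize}
We make two choices.

\smallskip
\noindent{\bf Case $d\ne0$.} Take $m=|d|$ points satisfying \eqref{eq:dc}, and
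let $k$ jump by the sign of $d$ at each of them. Let $V$ be a small
neighborhood of these points, and choose any $\varphi$ satisfying (I1) and
(I2).

\smallskip
\noindent{\bf Case $d=0$ and $0<\rho<\frac12$.} Choose $q\ge2$ with
$\|q\al\|_\T>\rho$. The set $X=\{\te:\ q\te\in[0,\rho]\bmod1\}$ consists of $q$
closed intervals. It has measure $\rho$ and is disjoint from $X+\al$.

Move its $2q$ endpoints slightly, keeping the total length equal to $\rho$.
Since $2q\ge4$, no difference of two endpoints is constant on this hyperplane.
Hence almost every choice satisfies \eqref{eq:dc}. Let $k$ be the
right-continuous indicator function of $X$, and let $V$ be a small neighborhood
of $X$. Choose $\varphi$ satisfying (I1) and (I2), with $\varphi=-\log3$ where
$k=1$ and $\varphi\ge\log3$ where $k=0$. In this case
\begin{equation}\label{eq:init}
\int_0^1k=\rho,\qquad|\varphi|\ge\log3 .
\end{equation}

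\subsection{The starting lemma}
Put $u=0$, $s=1$ and
\begin{equation}\label{eq:F0}
F(\te)x=\frac{x}{x+e^{\varphi(\te)}(1-x)} .
\end{equation}
Lift $F(\te)$ so that $[0,1]$ goes from sheet $0$ to sheet $k(\te)$. This is a
strip system, and its function $\varphi$ is the given one.

\begin{lemma}[The starting lemma]\label{l.start}
For every large $Q$, this strip system is part of a configuration of size
$(Q,4Q,2)$, with $\delta=1$ and with $\beta=0$ for every gate.
\end{lemma}

\begin{proof}
Of two consecutive points of an orbit, at least one lies outside $V$. So
$\Phi_n\ge4n-6$ everywhere, and $\Phi_n(\te)\ge4n$ if $\te\notin V$. This gives
(C1).

Put a forward gate at $c_i+\al$ and a backward gate at $c_i$, both with
$\ell=1$, $\beta=0$ and $\gamma=1$. For both gates let $p=2$ on the side that
corresponds to $\varphi=\log3$ in (I1), and $p=4$ on the other side. Then (G1)
and (C2) hold.

The interval of the forward gate lies in $V+\al$, so it is disjoint from $V$.
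Hence $\e_n\le e^{-4}$ there for $n\ge1$. By \eqref{eq:h}, $F_n$ then maps
$\{\xi\ge0\}$ into $\{0\le\xi\le2\}$. This gives (G2), the case $n=0$ being
clear. The backward sums start in $V-\al$, so the same argument applies to the
backward gate.

On the two sides of $c_i$, the map \eqref{eq:F0} equals
\[
-\frac12-\frac{3/4}{x-3/2}\quad(\varphi=\log3),\qquad\qquad
\frac32-\frac{3/4}{x+1/2}\quad(\varphi=-\log3).
\]
On both sides, therefore,
\[
T_{-p}FT_{-p}(x)=-\frac52-\frac{3/4}{x-7/2}.
\]
On the first side this map sends $[2,3]$ to sheet $k$. On the second side it
sends $[4,5]$ to sheet $k$, and $k$ is larger by one there. The pole $7/2$ lies
between the two intervals, so the two lifts agree. This proves (C3).
\end{proof}

\section{{\bf The Induction}}\label{s.ind}

\subsection{Statement of the Induction Theorem}
In this section, constants $C$ and the meaning of ``large'' depend only on
$\kappa,\tau,m$. Constants $C_r$ may also depend on $r$.

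\begin{theorem}[Iteration Lemma]\label{t.iter}
Consider a configuration of size $(Q,R,\lambda)$, where $Q$ is a large integer
and $\lambda\ge1+1/Q$. Then there is a configuration $(F^*,u^*,s^*)$, with the
same function $k$, of size
\[
(Q^*,R^*,\lambda^*)=\big(Q^{8\tau},\ (1+4/Q)R,\ \lambda-1/Q\big),
\]
with the following properties.
\begin{enumerate}
\item For some $N\ge Q^2$, the forward centers have moved by $N\al$ and the
backward centers by $-N\al$.
\item $\delta^*\le e^{-Q}$, and $M_r^*\le M_r^{C_r}$ for every $r$.
\item $F^*=U_1FU_2$, where $U_1,U_2$ are piecewise smooth and unipotent, and
\[
\|U_j-I\|_r\le M_r^{C_r}(\delta+e^{-Q})\quad\text{for every }r .
\]
\item Each $U_j(\te)$ either is a translation $T_t$ with $|t|\le Q\delta$, or
satisfies $\|U_j(\te)-I\|\le2R^2(\delta\sup\beta+e^{-Q})$.
\end{enumerate}
\end{theorem}

\subsection{Proof of the Induction}
We remove the discontinuity at a gate by pushing the incoming strip off the
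stable direction. The strip then follows the old unstable direction and becomes
exponentially thin. When it returns to the gate, we push it back to the stable
direction. That return is the new gate.

\medskip
\noindent{\bf Step 1: the towers.}
By Dirichlet's theorem applied to $Q^2\al$, there is an integer $N$ with
\[
Q^2\le N\le2Q^3,\qquad\|N\al\|_\T\le\frac1{2Q}.
\]
Put
\[
H=2Q^4,\qquad\ell^*=Q^5,\qquad\omega=Q^{-7\tau}.
\]
By the Diophantine condition and \eqref{eq:dc}, the points $c_i+j\al$ with
$|j|\le Q^6$ are more than $4\omega$ apart.

For a forward gate let $W=B(a,\omega)$. Its \emph{tower} consists of the
\emph{floors} $W+n\al$, $0\le n\le N+\ell^*$. For a backward gate use $W-n\al$.
All floors of all towers are pairwise disjoint. A floor contains no point of
$Z$ except possibly its center. Two visits of an orbit to the same $W$ are more
than $Q^6$ steps apart. Finally, $W+N\al\subset P$ for a forward gate.

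We describe the construction for a forward gate. For a backward gate we apply
it to the reversed system. The functions $u,s$ change only on the floors. The
map $F$ changes only by inserting maps of the fibers over the floors: after
the arriving step in a forward tower, and before the leaving step in a backward
tower. So all gates can be treated at the same time.

\medskip
\noindent{\bf Step 2: the new strip system.}
Fix a smooth function $\chi_0:\R\to[0,1]$ that has compact support in $(-1,1)$
and equals $1$ on $[-\frac12,\frac12]$. For $\te\in W$ write $\te_n=\te+n\al$
and put
\[
\chi=\chi_0\Big(\frac{\te-a}\omega\Big),\qquad
\eta=p\,\frac{e^{H\chi}-1}{e^H-1}\in[0,Q],\qquad b=\beta\chi .
\]
For $0\le n\le N$ let
\[
G_n=F_n(\te)\ \text{ if }n<\ell,\qquad
G_n=F_n(\te)Y_\te(b)\ \text{ if }n\ge\ell .
\]
Let $h_n,w_n$ be the corresponding functions \eqref{eq:h}. Put
\begin{equation}\label{eq:mu}
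\mu_n=h_n(\eta+1)-h_n(\eta)=\frac{\e_n}{w_n(\eta)w_n(\eta+1)},\qquad
\mu=\mu_N .
\end{equation}
These numbers are positive by Lemma~\ref{l.w}. By (C1),
\begin{equation}\label{eq:epsN}
\e_N\le e^{Q-Q^2}.
\end{equation}
Hence $h_N$ is concave on $[0,\infty)$, and $\mu\le h_N(1)\le1$. For the upper
part of the tower put
\[
\tilde\e_j=\e_j(\te_N),\qquad\tilde w_j=\tilde\e_j+(1-\tilde\e_j)\mu .
\]
Since $\te_N\in P$, Lemma~\ref{l.w} applies to $\tilde w_j$. Also
$\mu\le\tilde w_j\le3$.

Define $F^*$ by inserting four maps:
\begin{equation}\label{eq:ins}
\begin{array}{ll}
T_{-\eta g(\te)}&\text{after the step arriving at }\te,\\[2pt]
Y_{\te_\ell}(b\e_\ell)&\text{after the step arriving at }\te_\ell,\\[2pt]
T_{g(\te_N)h_N(\eta)}&\text{after the step arriving at }\te_N,\\[2pt]
Y_{\te_{N+\ell^*}}\big(-(1-\mu)\tilde\e_{\ell^*}/\mu\big)
&\text{after the step arriving at }\te_{N+\ell^*}.
\end{array}
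\end{equation}
Define $(s^*,u^*)$ by giving their old coordinates $\xi$:
\begin{equation}\label{eq:new}
\begin{array}{ll}
\big(h_n(\eta),\,h_n(\eta+1)\big)&\text{over }\te_n,\quad 0\le n<N,\\[2pt]
\big(0,\,\mu/\tilde w_j\big)&\text{over }\te_{N+j},\quad 0\le j<\ell^*.
\end{array}
\end{equation}
On the top floor, and outside the towers, keep $(s,u)$.

By Lemma~\ref{l.transport}, $s^*$ and $u^*$ are invariant under $F^*$. Indeed,
the first insertion sends the coordinates $(0,1)$ to $(\eta,\eta+1)$. The
second turns $F_n$ into $G_n$. The third sends $(h_N(\eta),h_N(\eta+1))$ to
$(0,\mu)$. The fourth restores $(0,1)$.

Where $\chi=0$ we have $\eta=b=0$ and $\mu=1$, so nothing changes. The new data
are therefore smooth across the boundaries of the floors. We have $u^*<s^*$.
Moreover $[u^*,s^*]\subset[-R,R]$. On the first $N$ floors this follows from
Lemma~\ref{l.w}, and on the others the new strip lies in the old one.

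Replace $\chi$ by $t\chi$ with $0\le t\le1$. For each phase, the new maps and
the new endpoints vary continuously with $t$, and the endpoints stay finite. So
the sheet to which they are sent does not depend on $t$. Hence $(F^*,u^*,s^*)$
is a strip system with the same $k$.

\medskip
\noindent{\bf Step 3: condition (C1).}
Translations have derivative $1$. So $\varphi$ is unchanged on the step
arriving at $W$, and \eqref{eq:diff} gives
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi^*_n(\te)&=\log\frac{w_n(\eta+1)}{w_n(\eta)}\quad(0\le n\le N),\\
\Phi^*_j(\te_N)&=\Phi_j(\te_N)+\log\tilde w_j\quad(0\le j<\ell^*),\\
\Phi^*_{\ell^*}(\te_N)&=\Phi_{\ell^*}(\te_N)+\log\mu .
\end{aligned}
\end{equation}
For $n\le N$ we have $|\Phi_n|\le NQ\le H$. By Lemma~\ref{l.w} and
\eqref{eq:mu}, the logarithms of $w_n(\eta)$, $w_n(\eta+1)$, $\mu_n$ and
$\tilde w_j$ are at most $CQ^4$ in absolute value. Thus
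$|\log g^*|\le CQ^4$. Also, the sum of $\varphi^*-\varphi$ over any consecutive
steps of one passage through a tower is at most $CQ^4$ in absolute value. In
particular $|\varphi^*|\le CQ^4$.

An orbit segment of length $n$ meets at most $2m(nQ^{-6}+2)$ such passages.
Therefore, for all phases,
\begin{equation}\label{eq:hyp}
\Phi_n^*\ge(\lambda-1/Q)n-CQ^4 .
\end{equation}
This proves (C1).

\medskip
\noindent{\bf Step 4: the new gate.}
Its center is $a^*=a+N\al$ and its integer is $\ell^*$. Write the points of
$P^*=B(a^*,1/Q^*)$ as $\te_N$. Then $\chi=1$, $\eta=p$ and $b=\beta$ at $\te$.
Put $\zeta=\gamma(\te)/g(\te)\in[1/Q,1]$ and define
\begin{align*}
p^*(\te_N)&=\frac{h_N(p)-h_N(\zeta)}\mu
=(p-\zeta)\frac{w_N(p+1)}{w_N(\zeta)},\\
\gamma^*(\te_N)&=Q^{-4}g(\te_N)\big(h_N(\zeta)-h_N(\zeta/2)\big)
=\frac{Q^{-4}g(\te_N)\,\e_N\,\zeta}{2\,w_N(\zeta)\,w_N(\zeta/2)},\\
\beta^*(\te_N)&=1-\mu .
\end{align*}
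By \eqref{eq:epsN}, $w_N(\xi)=(1+o(1))\xi$ as $Q\to\infty$, uniformly for
$\xi\ge1/(2Q)$. Since $g^*(\te_N)=\mu g(\te_N)$, we get
\[
p^*=(1+o(1))\frac{(p-\zeta)(p+1)}{\zeta},\qquad
\frac{\gamma^*}{g^*}=(1+o(1))\frac{p(p+1)}{Q^4\zeta},\qquad
\mu\le\e_N .
\]
The inequalities in (G1) follow.

The point $a^*$ is not in $Z$, so $s^*=s$ is smooth near it. Near $a$, the map
$G_N$ is a product of corrected steps, so it is smooth by (C3). Hence
$G_N(s-\gamma)$ and $G_N(s-\gamma/2)$ are smooth near $a$. Their difference is
$Q^4\gamma^*$. This proves (G1). Condition (C2) is clear from the construction.

Next we check (C3). The insertions \eqref{eq:ins} are smooth for $\te\neq a$.
Near $\te=a$ the first two are the old corrections, so $F^*$ is smooth at the
old singular points. The old $F$ is smooth at the two other steps. At the step
arriving at $\te_N$, the first new correction leaves the translation by
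\[
g(\te_N)h_N(p)-p^*g^*=g(\te_N)h_N(\zeta)=s(\te_N)-G_N(s-\gamma),
\]
which is smooth near $a$. By \eqref{eq:Phi} we have
$\e^*_{\ell^*}(\te_N)=\tilde\e_{\ell^*}/\mu$. On the top floor $s^*=s$ and
$g^*=g$. So the second new correction is the inverse of the fourth insertion.
This proves (C3).

For (G2), consider the interval $[s-4Q^*g^*,s]$ over $\te_N\in P^*$. It lies in
the old strip, because $4Q^*\mu\le1$ by \eqref{eq:epsN}. For $n<\ell^*$ we have
$F_n^*(\te_N)=F_n(\te_N)$, so its image lies in the old strip too. For
$n\ge\ell^*=Q^5$, \eqref{eq:hyp} gives $\e_n^*\le1/Q$. By \eqref{eq:h} for the
new system, the new coordinate of the image lies in $[0,1+2/Q]$. Since
$g^*\le2R$, the image lies in $[-R^*,R^*]$.

Finally we bound the defect. On $P^*$ we have $g^*\le\e_Ne^Q\le e^{-Q}$. For
all $\te\in W$,
\begin{equation}\label{eq:close}
\frac{\tilde\e_{\ell^*}}{\mu\,g(\te_{N+\ell^*})}\le e^{-Q^5+CQ^4}\le e^{-Q}.
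\end{equation}
Hence $\delta^*\le e^{-Q}$.

\medskip
\noindent{\bf Step 5: derivatives.}
Fix $r$. For functions $f$ and $\varrho>0$ on $W$, write $f=O_r(\varrho)$ if
$|\partial_\te^jf|\le M_r^{C_r}\varrho$ pointwise on $W\setminus\{a\}$ for
$0\le j\le r$. The Leibniz and chain rules give three facts.
\begin{itemize}
\item Such bounds can be added and multiplied.
\item If $f=O_r(1)$, then $e^f=O_r(e^f)$.
\item If $f>0$ and $f=O_r(f)$, then $1/f=O_r(1/f)$. If moreover
$|\log f|\le Q^C$, then $\log f=O_r(1)$.
\end{itemize}
Each quantity below needs a bounded number of these operations.

The numbers $N,\ell^*,H,1/\omega$ are bounded by fixed powers of $Q$. So the
Birkhoff sums that occur are $O_r(1)$. Hence each of the functions
$f=\e_n,\tilde\e_j,g(\te_n),\zeta$ satisfies $f=O_r(f)$. From the formula for
$\eta$,
\[
\eta=O_r\big(e^{H(\chi-1)}\big)=O_r(\eta+e^{-H}).
\]
Also $e^{-H}\le\e_n$ for $n\le N$. Thus each $y\in\{\eta,\eta+1,\zeta,\zeta/2\}$
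satisfies $y=O_r(\e_n+y)$. By Lemma~\ref{l.w},
\[
w_n(y)=O_r(\e_n+y)=O_r(w_n(y)),\qquad h_n(y)=O_r(1).
\]
By \eqref{eq:mu}, $\mu_n=O_r(\mu_n)$. Using Lemma~\ref{l.w} again,
$\tilde w_j=O_r(\tilde\e_j+\mu)=O_r(\tilde w_j)$.

Now \eqref{eq:new}, \eqref{eq:Phi} and the formulas of Step 4 show that
$u^*$, $s^*$, $\log g^*$, $\varphi^*$, $p^*$, $\beta^*$ and $\log\gamma^*$ are
all $O_r(1)$. This proves (2).

Both $\te$ and $\te_N$ lie in $P$, where $g\le\delta$. So the two translations
in \eqref{eq:ins} are by amounts $O_r(\delta)$. These amounts are at most
$Q\delta$, since $\eta\le Q$ and $h_N(\eta)\le2$. By \eqref{eq:Y}, the other
two insertions are $I+t\left(\begin{smallmatrix}-s&s^2\\-1&s\end{smallmatrix}\right)$
with
\[
t=\chi\beta\,\frac{\e_\ell}{g(\te_\ell)}\qquad\text{and}\qquad
t=-(1-\mu)\frac{\tilde\e_{\ell^*}}{\mu\,g(\te_{N+\ell^*})}.
\]
The first value is $O_r(\delta)$ and is at most $\delta\sup\beta$. By
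\eqref{eq:close}, the second is $O_r(e^{-Q})$ and is at most $e^{-Q}$ in
absolute value. The matrix multiplying $t$ has norm $1+s^2\le2R^2$. This proves
(3) and (4). \qed

\section{{\bf Non-minimality: Proof of Theorems~\ref{t.main}
and~\ref{t.degree}}}\label{s.limit}

Start from Lemma~\ref{l.start} with a large integer $Q_0$, and apply
Theorem~\ref{t.iter} repeatedly. We get configurations
$(F^{(i)},u^{(i)},s^{(i)})$ of size $(Q_i,R_i,\lambda_i)$, where
$Q_i=Q_0^{(8\tau)^i}$. Since $\sum1/Q_i$ is small, we have $\lambda_i\ge3/2$
and $R_i\le R_\infty:=8Q_0$. So the iteration never stops.

\subsection{The limit is smooth}
Fix $r$. At stage $i\ge1$ the defect is at most $e^{-Q_{i-1}}$, and $\log M_r$
grows at most exponentially in $i$. Since $Q_{i-1}$ grows doubly exponentially,
the bounds in Theorem~\ref{t.iter}(3) are summable. Therefore $F^{(i)}$
converges uniformly to a map $A:\R\to\G$ with $A(\te+1)=A(\te)+d$. For every
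$j$, the piecewise derivatives $\partial^jF^{(i)}$ of the matrices converge
uniformly to some function $A^{[j]}$.

By (C3) and Theorem~\ref{t.iter}(1), any given point is a smooth point of
$F^{(i)}$ for all large $i$. Hence $A$ and all the $A^{[j]}$ are continuous.
By uniform convergence, the jumps of $\partial^jF^{(i)}$ then tend to $0$.
There are at most $4m$ of them per period. Passing to the limit in the
fundamental theorem of calculus gives $\partial A^{[j]}=A^{[j+1]}$. So $A$ is
$C^\infty$. Since $d$ is even, it defines a map $\T\to\SL$ of degree $d$.

\subsection{The dynamics of the limit}
Fix $\te$, and let $x$ be a limit point of $u^{(i)}(\te)$. Along the
corresponding subsequence,
\begin{equation}\label{eq:bdd}
A_n(\te)x=\lim u^{(i)}(\te+n\al)\in[-R_\infty,R_\infty]
\qquad\text{for all }n\in\Z .
\end{equation}
So $f_A$ is not minimal. For $n\ge0$, the copy of $x$ in sheet $0$ is sent to
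sheet $k_n(\te)$. Hence Lemma~\ref{l.trans} applies to $A$.

If $B\in\SL$ maps a point $x\in[-R_\infty,R_\infty]$ into the same interval,
then $C^{-1}\|B\|^{-2}\le\partial_xB(x)\le C\|B\|^2$, with $C$ depending on
$R_\infty$. Thus $e^{2\Phi_n}\le C^2\|F^{(i)}_n\|^4$, and
$L(F^{(i)})\ge\lambda_i/2\ge1/2$. So
$\frac1n\int\log\|F_n^{(i)}\|\ge1/2$ for all $n$ and $i$. Letting $i\to\infty$
gives $L(A)\ge1/2$.

With the initial data for $d\neq0$, this proves Theorem~\ref{t.degree}.

\subsection{The Schr\"odinger form}
Take the initial data for $d=0$ and $\rho<1/2$. By Lemma~\ref{l.trans} and
\eqref{eq:init}, $\rho(A)=\rho$ and $f_A$ is transitive.

The lower left entry of $F^{(0)}$ has absolute value
$2|\sinh(\varphi/2)|\ge2/\sqrt3$. Multiplication by a translation, on either
side, does not change this entry. Now use Theorem~\ref{t.iter}(4). At stage $0$
we have $\delta=1$ and $\beta=0$, and at stage $i\ge1$ we have
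$\delta\le e^{-Q_{i-1}}$. Hence $\|F^{(i)}\|_0\le CQ_0^2$ for all $i$, with $C$
independent of $Q_0$. The factors that are not translations change the lower
left entry by at most $CQ_0^4e^{-Q_0}$ in total. So for large $Q_0$ the lower
left entry of $A$ never vanishes.

Lemma~\ref{l.form} now conjugates $f_A$ to the projective action of some
$S^{-v}$. The conjugacy preserves the exponent, the rotation number and
transitivity. It also preserves \eqref{eq:bdd}, with a different bound. A
bounded orbit $y_n=\psi_n/\psi_{n-1}$ is bounded away from $0$, because
$1/y_n=-v(\te+n\al)-y_{n+1}$. This proves Theorem~\ref{t.main} for $\rho<1/2$.

The reflection $y\mapsto-y$ replaces $v$ by $-v$ and $\rho$ by $1-\rho$. This
gives the case $\rho>1/2$. \qed

\section{{\bf Large Deviation and Minimality: Proof of
Theorem~\ref{t.analytic}}}\label{s.analytic}

In this section $A$ is analytic and nonuniformly hyperbolic, and $L=L(A)$.
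Constants depend on $A$ and $\al$. For complex $z$ near $\R$ and an interval
$J=[j,j+n)$ of integers, put
\[
D_n(z)=nL-\log\|A_n(z)\|,\qquad D_J(z)=D_n(z+j\al).
\]
These functions are superharmonic in $z$ and superadditive in $J$. We use three
known facts.
\begin{itemize}
\item[(F1)] $\limsup_n\frac1n\sup_{\te\in\T}\log\|A_n(\te)\|\le L$; see
\cite{Fu}.
\item[(F2)] For every $\e>0$ there is $\sigma>0$ such that
$\Leb\{\te\in\T:D_n(\te)>\e n\}\le e^{-n^\sigma}$ for large $n$. See
\cite{BG,BJ}, and \cite{JKS} for general analytic cocycles.
\item[(F3)] The Oseledets directions $u(\te)\ne s(\te)$ exist almost
everywhere. The lifts $\nu_u,\nu_s$ of Lebesgue measure to their graphs are the
only ergodic invariant probability measures of $f_A$; see \cite{H}.
\end{itemize}
Apply (F1) at one large time, and then use continuity and subadditivity. This
gives, uniformly,
\begin{equation}\label{eq:up}
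D_J(z)\ge-o(n)\qquad\text{for }|J|\le2n,\ |\mathrm{Im}\,z|\le1/n .
\end{equation}
Consequently, if $K$ is fixed and $J_1,\dots,J_K$ are disjoint subintervals of
such a $J$, then
\begin{equation}\label{eq:super}
D_J\ge D_{J_1}+\dots+D_{J_K}-o(n).
\end{equation}

\subsection{Large deviations and good scales}
The first lemma is a version of the sharp large deviation theorem of Goldstein
and Schlag \cite{GS}. We prove it under our Diophantine condition.

\begin{lemma}\label{l.ldt}
There is $c>0$ such that, for every $\e>0$ and all large $n$,
\[
\Leb\{\te\in\T:\ D_n(\te)>\e n\}\le e^{-c\e n}.
\]
\end{lemma}

\begin{proof}
Let $r=n^{-\tau-1}$ and $x\in\T$. The discs of radius $4r$ centered at
$x-j\al$, $0\le j<n$, are disjoint modulo $1$. On a fixed strip we have
$0\le\log\|A_{2n}\|\le Cn$. So the Riesz mass of $D_{2n}$ on a smaller strip is
at most $C_1n$ per period. Hence one of the discs, with index $j$, carries mass
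at most $C_1$.

By \eqref{eq:up}, adding a constant $o(n)$ makes $D_{2n}$ nonnegative on this
disc. By the Riesz decomposition, it is then the sum of a nonnegative harmonic
function and a Green potential $\Gamma$ of mass at most $C_1$. By (F2),
$D_{2n}\le o(n)$ at some point of the real interval $I=B(x-j\al,r)$. By
Harnack's inequality the harmonic part is $o(n)$ on $I$. So
$D_{2n}\le\Gamma+o(n)$ on $I$.

The Green function of the disc is at most $\log(8r/|z-z'|)$. Jensen's
inequality therefore gives $\int_Ie^{\Gamma/(2C_1)}\le Cr$.

If $\te\in B(x,r)$ and $D_n(\te)>\e n$, then $D_{2n}(\te-j\al)\ge\e n-o(n)$ by
\eqref{eq:super}. The set of such $\te$ thus has measure at most
$Cr\exp(-(\e n-o(n))/(2C_1))$. Cover $\T$ by at most $1/r$ intervals $B(x,r)$
and take $c=1/(3C_1)$.
\end{proof}

The next lemma holds at every phase. A related bound on the number of resonant
regions is used in \cite{HSY}.

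\begin{lemma}\label{l.good}
For every $\te\in\T$ we have
$\limsup_{n\to\infty}\frac1n\log\|A_{-n}(\te)\|=L$.
\end{lemma}

\begin{proof}
Otherwise there is $\e>0$ with $D_{[-n,0)}(\te)\ge2\e n$ for all large $n$.
Fix a large integer $b$ and put $J_j=[-b^{j+1},-b^j)$. Removing $b^j$ factors
changes $D$ by at most $Cb^j$. So $D_{J_j}(\te)\ge\e b^{j+1}$ for all large
$j$. By the trivial derivative bound, there is $C_2\ge1$ such that
\[
D_{J_j}(z)\ge\e b^{j+1}-1\qquad\text{for }|z-\te|\le e^{-C_2b^{j+1}}.
\]

Fix an integer $K>2C_2/(c\e)$. Put $t=b^i$ and $n=b^{i+K}$, and let
$i\to\infty$. For $i\le j<i+K$, apply the minimum principle on the annulus
$e^{-C_2b^{j+1}}\le|z-\te|\le1/n$, using \eqref{eq:up} on the outer circle. For
$|z-\te|\le e^{-t}$ we get
\[
D_{J_j}(z)\ge(\e b^{j+1}-1)\frac{t-\log n}{C_2b^{j+1}-\log n}-o(n)
=\frac{\e t}{C_2}-o(t).
\]
By \eqref{eq:super}, $D_{[-n,0)}>K\e t/(2C_2)$ on a real interval of length
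$2e^{-t}$. The ratio $t/n$ is fixed, so Lemma~\ref{l.ldt} bounds this length by
$\exp(-cK\e t/(2C_2))<e^{-t}$. This is a contradiction.
\end{proof}

\subsection{The fibers of the minimal set}
Let $M$ be a minimal set. It projects onto $\T$. Suppose that it carries only
one of $\nu_u,\nu_s$. Then it is uniquely ergodic by (F3). So vectors with
direction in $M$ are uniformly exponentially expanded, or uniformly
exponentially contracted. In both cases $A$ is uniformly hyperbolic, which is
excluded. Therefore
\[
M=\operatorname{supp}\nu_u=\operatorname{supp}\nu_s ,
\]
and $M$ is unique.

We measure distances in $\PP$ by angles. Let $u_n(\te)$ be the direction most
contracted by $A_{-n}(\te)$, that is, the $n$-step unstable direction of
\cite{WZ}. Suppose that a unit vector $e$ makes an angle $\vartheta$ with the
most contracted direction of $B\in\SL$. Then
\begin{equation}\label{eq:angle}
|\sin\vartheta|\le\|Be\|/\|B\| .
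\end{equation}
It follows that $\operatorname{dist}(u_{n+1},u_n)\le C\|A_{-n}\|^{-2}$. Also
$u_n\to u$ almost everywhere. Apply Lemma~\ref{l.ldt} with $\e=L/2$ at all
times $\ge n$. With $c'=cL/2$ we get, for large $n$,
\begin{equation}\label{eq:un}
\Leb\{\te:\ \operatorname{dist}(u(\te),u_n(\te))>Ce^{-Ln}\}\le Ce^{-c'n}.
\end{equation}

Suppose that some fiber $M_{\te_0}$ is disconnected. Choose two disjoint closed
arcs $K_1,K_2$ whose interiors cover $M_{\te_0}$ and both meet it. By
compactness, $M_\te\subset K_1\cup K_2$ for all $\te$ in an open interval
$U\ni\te_0$. The sets
\[
X_i=\{\te\in U:\ u(\te)\in K_i\},\qquad i=1,2,
\]
cover $U$ up to a null set. Both have positive measure, because
$M=\operatorname{supp}\nu_u$.

Slide a short interval from a density point of $X_1$ to a density point of
$X_2$. This gives a compact interval $I_0\subset U$ in which both sets have
density exactly $1/2$. Any such interval contains one of half its length with
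the same property, as we see by sliding from its left half to its right half.
We obtain nested intervals $I_j$, with $|I_j|=2^{-j}|I_0|$, in which both sets
have density $1/2$. Let $\te_*$ be their common point.

Fix $0<\e<\min\{c',L\}/4$. By Lemma~\ref{l.good} there are arbitrarily large
$n$ with $\|A_{-n}(\te_*)\|\ge e^{(L-\e)n}$. For such an $n$ choose $j$ with
$\frac12e^{-3\e n}\le|I_j|\le e^{-3\e n}$. By \eqref{eq:up} and Cauchy's
estimate, $\|\partial_\te A_{-n}\|\le e^{(L+\e)n}$ on $\T$. Hence
\[
\|A_{-n}(\te)-A_{-n}(\te_*)\|\le e^{-\e n}\|A_{-n}(\te_*)\|
\qquad\text{for }\te\in I_j .
\]
By \eqref{eq:angle}, $u_n(\te)$ is within $o(1)$ of $u_n(\te_*)$ on $I_j$.

The exceptional set in \eqref{eq:un} has measure $o(|I_j|)$. So both
$X_1\cap I_j$ and $X_2\cap I_j$ contain points outside it. At these points $u$
is within $o(1)$ of $u_n(\te_*)$. Letting $n\to\infty$ gives
$\operatorname{dist}(K_1,K_2)=0$, a contradiction. Thus every fiber of $M$ is
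connected.

\subsection{End of the proof}
Suppose that $M\ne\T\times\PP$. No fiber is all of $\PP$, since the orbit of a
full fiber is dense. This gives (2).

Over a neighborhood of any phase, $M$ misses some horizontal segment. Over that
neighborhood, the lifts of the segment cut the preimage of $M$ in the universal
cover $\R^2$ into relatively closed pieces. Each piece meets every vertical
line in a compact interval. Continue one piece along $\R$. We get a closed
connected set $M_0$, bounded over bounded sets of phases. The components of the
preimage of $M$ are the sets $M_0+(0,j)$, $j\in\Z$.

Let $\tilde f$ be a lift of $f_A$. Deck transformations and $\tilde f$ permute
the components. So there are integers $l,j$ with
\[
M_0+(1,l)=M_0,\qquad\tilde f(M_0)=M_0+(0,j).
\]
Apply $\tilde f$ to the first identity, using
$\tilde f(\te+1,y+l)=\tilde f(\te,y)+(1,l+d)$. This gives $d=0$. The function
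$y-l\te$ is bounded on $M_0$, so the second identity gives $\rho(A)=l\al$
modulo $1$. This is (1).

The two endpoints of $M_\te$ define measurable invariant graphs. By (F3), each
of them equals $u$ or $s$ almost everywhere. For almost every $\te$, the fiber
$M_\te$ contains the two distinct points $u(\te)$ and $s(\te)$, so its
endpoints are distinct. This gives (3). \qed

\appendix

\section{{\bf Proof of Lemmas~\ref{l.transport}--\ref{l.form}}}\label{s.app}

\begin{proof}[Proof of Lemma~\ref{l.transport}]
Use the coordinate $z=1/\xi-1=(x-u)/(s-x)$. The map $F(\te)$ fixes $0$ and
$\infty$, so it is multiplication by a positive number. Comparing the
derivatives at $u$ and $s$ shows that this number is $e^{-\varphi(\te)}$. The
map $Y_\te(b)$ is $z\mapsto z+b$. This gives the commutation relation and
$1/h(\xi)-1=\e_n(1/\xi-1+b)$, which is \eqref{eq:h}. The first identity in
\eqref{eq:diff} follows by subtraction. The second holds because
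$h'=\e_n/w^2$ and $x$ is an affine function of $\xi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.w}]
By (G2), $F_n(\te)$ has no pole for $\xi\in[0,4Q]$. So the affine function
$\e_n+(1-\e_n)\xi$ is positive there. Hence $\e_n\le2$, and $w\ge\e_n/2$ on
$[0,2Q]$.

If $\e_n\le1/2$, then $w(\xi)\ge\xi/2$. Otherwise $w(\xi)\ge1/4\ge\xi/(8Q)$. In
both cases $\e_n+\xi\le(2+8Q)w(\xi)$, which gives the lower bound. The upper
bound holds because $b\le1$. Finally, $Y_\te(b)$ maps $\{0\le\xi\le2Q\}$ into
itself, so the last claim follows from (G2).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.trans}]
The map $A_n(\te)$ is a lift of a circle homeomorphism. So it displaces every
point by $k_n(\te)$, up to an error of at most $2$. For $d=0$ this gives
$\rho(A)=\int_0^1k$ modulo $1$.

The rest is the winding argument of \cite{KKHO,JS}. Suppose that $f_A$ is not
transitive. Then there are two horizontal segments $\Gamma_1,\Gamma_2$ with
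disjoint orbits. Finitely many iterates of $\Gamma_2$ are continuous graphs
over compact intervals whose interiors cover $\T$. Each $f_A^n(\Gamma_1)$ is a
continuous graph that avoids them. So the vertical oscillation of its lift is
bounded independently of $n$.

Hence $k_n$ has uniformly bounded oscillation on the open interval $U$ below
$\Gamma_1$. Since $k_n(\te+j\al)=k_{n+j}(\te)-k_j(\te)$, the same holds on
$U+j\al+l$ for any fixed $j\ge0$ and $l\in\Z$. Finitely many of these intervals
cover $[0,1]$. So the oscillation of $k_n$ on $[0,1]$ is bounded.

Since $k_n(1)-k_n(0)=nd$, we get $d=0$. Put $\bar k=\int_0^1k$. Then
$k_n-n\bar k$ is uniformly bounded. The bounded measurable function
$\Psi=\limsup_n(k_n-n\bar k)$ satisfies
$\Psi(\te+\al)=\Psi(\te)+\bar k-k(\te)$. So $e^{2\pi i\Psi}$ is an
eigenfunction of the rotation by $\al$, with eigenvalue $e^{2\pi i\bar k}$.
Therefore $\bar k\in\Z+\al\Z$.
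\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.form}]
We can write $A(\te)x=a(\te)-e^{t(\te)}/(x-b(\te))$ with smooth real functions
$a,b,t$. Solve $\sigma(\te)+\sigma(\te+\al)=t(\te)$ by Fourier series. The
solution is smooth, because $|1+e^{2\pi in\al}|\ge\|2n\al\|_\T$ and $\al$ is
Diophantine. In the variable $y$ defined by $x=b(\te)+e^{\sigma(\te)}y$, the
map becomes
\[
y\mapsto-v(\te)-\frac1y,\qquad
v(\te)=e^{-\sigma(\te+\al)}\big(b(\te+\al)-a(\te)\big).\qedhere
\]
\end{proof}

\section{{\bf Application to the almost Mathieu operator}}\label{s.amo}

\begin{proof}[Proof of Corollary~\ref{c.amo}]
The exponent is at least $\log\lambda>0$ \cite{H}. The cocycle is uniformly
hyperbolic exactly when $E\notin\Sigma$ \cite{Jo}. In that case there is a
continuous invariant graph, so the action is not minimal.

Let $E$ tend monotonically to an endpoint $E_0$ of a component of
$\R\setminus\Sigma$, from inside that component. We use the classical
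monotonicity argument of \cite{H,Jo}. The stable and unstable graphs turn in
opposite directions without meeting. So one of the two closed annuli between
them decreases. The intersection of these annuli is a proper nonempty compact
set, and it is invariant at energy $E_0$.

It remains to treat the other energies in $\Sigma$. For Diophantine $\al$ and
$\lambda>1$, every number in $(\Z+\al\Z)\cap[0,1]$ is the value of the
integrated density of states on a component of $\R\setminus\Sigma$ \cite{AJ}.
Since $\Sigma$ is the support of the density of states, that value is taken
only on the closure of the component. So at the remaining energies the rotation
number is not in $\al\Z$ modulo $1$. Theorem~\ref{t.analytic} then gives
minimality.
\end{proof}

\end{document}
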